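\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\At}{\widetilde{\mathbf{A}}}
\newcommand{\Et}{\widetilde{\mathbf{E}}}
\newcommand{\eps}{\underline{\varepsilon}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Md}{\mathrm{M}_d}
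\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title{Locally analytic orbits and overconvergent $\varphi$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field, and let $H\subset G_K$ be the absolute Galois group of the cyclotomic tower or of a Kummer tower. The $p$-adic representations of $H$ are classified by \'etale $\varphi$-modules. By theorems of Cherbonnier--Colmez and Gao--Poyeton, those which extend to $G_K$ are overconvergent. In this paper, we determine all the overconvergent ones: a representation of $H$ is overconvergent if and only if its $G_K$-conjugates vary locally analytically, if and only if it is a quotient of a norm-continuous Banach representation of $G_K$. More generally, we show that the decay of the Frobenius matrix matches the regularity of the conjugation orbit, for all rates between overconvergence and logarithmic decay. The proof uses Artin--Schreier theory and Hilbert symbols, and is independent of the two theorems above.
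\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main theorem}

Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$, and let $G_K:=\Gal(\overline K/K)$. Fontaine's $(\varphi,\Gamma)$-modules (cf. \cite{Fon90}) and Caruso's $(\varphi,\tau)$-modules (cf. \cite{Car13}) are both built in two stages. One restricts a representation of $G_K$ to the Galois group $H$ of a tower, whose representations are the same as \'etale $\varphi$-modules over a field of Laurent series. One then records the remaining Galois action. In order to do $p$-adic analysis with these modules, one needs the Laurent series to converge on some annulus. This \emph{overconvergence} was proved by Cherbonnier and Colmez for the cyclotomic tower (cf. \cite{CC98}), and by Gao and Poyeton for the Kummer tower (cf. \cite{GP21}; the case of finite $k$ is due to Gao and Liu \cite{GL20}).

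Overconvergence is a property of the representation of $H$ alone, and not every representation of $H$ has it (cf. \cite{Ber04}). Extending to $G_K$ is sufficient, but far from necessary. So what does overconvergence mean in terms of Galois theory? A principle due to Colmez, which guides the proofs in \cite{Ber16} and \cite{GP21}, is that it should have to do with local analyticity. We turn this principle into an equivalence.

\begin{notation}\label{nota fields}
Let $(\zeta_n)_{n\ge0}$ be a compatible system of primitive $p^n$-th roots of unity, and let $(\pi_n)_{n\geq0}$ be a compatible system of $p^n$-th roots of a uniformizer of $K$. Put $K_{p^\infty}:=\cup_nK(\zeta_n)$ and $K_\infty:=\cup_nK(\pi_n)$. Let $\chi$ be the cyclotomic character, and define $\xi:G_K\to\Zp$ by $g(\pi_n)=\zeta_n^{\xi(g)}\pi_n$. We treat two cases together:
\begin{itemize}
\item the \emph{cyclotomic case}, where $H:=\Gal(\overline K/K_{p^\infty})$ and $L:=K_{p^\infty}$;
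\item the \emph{Kummer case}, where $H:=\Gal(\overline K/K_\infty)$ and $L:=K_\infty K_{p^\infty}$.
\end{itemize}
Thus $G_L:=\Gal(\overline K/L)$ is contained in $H$ and is normal in $G_K$. Fix any $\tau\in G_K$ which topologically generates a copy of $\Zp$, such that $\chi(\tau)$ has infinite order in the cyclotomic case, and such that $\chi(\tau)=1$ and $\xi(\tau)\ne0$ in the Kummer case. For a continuous representation $\rho$ of $H$ and $h\in G_L$, define the \emph{orbit function}
$$\rho^\tau_h(a):=\rho(\tau^{-a}h\tau^a),\qquad a\in\Zp.$$
For a profinite group $G$, let $P_1(G):=G$ and $P_{n+1}(G):=\overline{P_n(G)^p[G,P_n(G)]}$ be the lower $p$-central series.
\end{notation}

A representation of $H$ is called \emph{overconvergent} if its $\varphi$-module has a basis in which the matrix of $\varphi$ is overconvergent (cf. Def. \ref{def conv}). A representation of $G_K$ on a $\Qp$-Banach space is called \emph{norm-continuous} if it is continuous for the operator norm. Here is our main result.

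\begin{thm}\label{thm main}
Let $\rho:H\to\GL(V)$ be a continuous representation on a finite dimensional $\Qp$-vector space. The following are equivalent.
\begin{enumerate}
\item $V$ is overconvergent.
\item For every $h\in G_L$, the function $\rho_h^\tau$ is locally analytic on $\Zp$.
\item There is a continuous $H$-equivariant linear surjection onto $V$ from a norm-continuous Banach representation of $G_K$.
\item There are an open subgroup $G\subset G_K$ and a lattice $\Lambda\subset V$ such that $(h-1)\Lambda\subset p^n\Lambda$ for all $n\ge1$ and all $h\in H\cap P_n(G)$.
\end{enumerate}
\end{thm}

The overconvergence theorems of \cite{CC98} and \cite{GP21} are the case of (3)$\Rightarrow$(1) where the Banach space is $V$ itself.

The equivalence of (1) and (2) belongs to a more general dictionary. A \emph{weight} is a sequence $\omega=(\omega_m)_{m\ge1}$ of positive real numbers with $\omega_{i+j}\ge\omega_i+\omega_j$ and $\omega_{m+1}=O(\omega_m)$. Say that $V$ is \emph{$\omega$-convergent} if, in some basis, the matrix of $\varphi$ has a pole of order $O(\omega_m)$ modulo $p^{m+1}$. Say that a continuous function on $\Zp$ is \emph{of class $\omega$} if its Mahler expansion has degree $O(\omega_m)$ modulo $p^{m+1}$.

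\begin{thm}\label{thm weight}
Let $\omega$ be a weight. Then $V$ is $\omega$-convergent if and only if $\rho_h^\tau$ is of class $\omega$ for every $h\in G_L$.
\end{thm}

For $\omega_m=m$, the two sides are overconvergence and local analyticity. For $\omega_m=p^{rm}-1$ with $r>0$, they are $r$-logarithmic decay of Frobenius and H\"older regularity of order $1/r$ (meaning that the Mahler coefficients satisfy $|a_j|=O(j^{-1/r})$). For representations which are trivial modulo $p$, we match the two bounds up to an \emph{additive} constant, see Thm. \ref{thm sharp}.

We mention two consequences. The first is that overconvergence is a group-theoretic notion, although an isomorphism of absolute Galois groups need not come from an isomorphism of fields.

\begin{cor}\label{cor anab}
Let $K$ and $K'$ be finite over $\Qp$. In the cyclotomic case, any isomorphism of profinite groups $G_K\simeq G_{K'}$ identifies the two subgroups $H$, as well as their overconvergent representations.
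\end{cor}

The second is a non-abelian form of Amice's description of locally analytic functions.

\begin{cor}\label{cor free}
Suppose $[K:\Qp]=n<\infty$ and $\zeta_1\notin K$. In the cyclotomic case, let $H^c\supset H$ be the absolute Galois group of the cyclotomic $\Zp$-extension. One can choose $\tau$ and $x_1,\dots,x_n\in H$ so that $\rho\mapsto(\rho^\tau_{x_1},\dots,\rho^\tau_{x_n})$ is a bijection
$$\Hom_{\mathrm{cont}}\big(H^c,\,1+p\Md(\Zp)\big)\ \simeq\ \mathcal C^0\big(\Zp,\,1+p\Md(\Zp)\big)^n,$$
and $\rho|_H$ is overconvergent if and only if these $n$ functions are locally analytic.
\end{cor}

\begin{rem}
\begin{enumerate}
\item The theorem of \cite{CC98} has several other proofs (cf. \cite{BC08,Ked15,Gao19}). Like \cite{GL20,GP21}, they start from a representation of $G_K$. We are not aware of an earlier Galois-theoretic criterion for representations of $H$. Building a basis modulo successive powers of $p$, as we do, is also the approach of \cite{GL20,Gao19}; there the bounds come from crystalline lifts.
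\item For unit-root $\varphi$-modules \emph{with connection}, overconvergence and logarithmic decay are characterized by ramification, by work of Tsuzuki \cite{Tsu98} and Kramer-Miller \cite{KM16}. Ramification does not detect overconvergence of $\varphi$ alone. In the Kummer case, with $u$ as in \S\ref{sub rings}, take $f=\sum_{m\ge0}p^mu^{-j_m}$ where $p\nmid j_m$ and $1\le j_m\le p^m$. The $\Zp$-extension defined by $\varphi(y)-y=f$ always has upper breaks $1,p,p^2,\dots$ (cf. \cite{KW18}). But the $\varphi$-module with matrix $\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$ is overconvergent only when $j_m=O(m)$.
\item The abelian prototype of Thm. \ref{thm main} is Colmez's dictionary between polar parts of overconvergent series and locally analytic functions (cf. \cite{Col10a,Col10b}). The closest precedent we know for condition (4) is the work of Abrashkin \cite{Abr14,Abr17}. For quotients of $G_K$ of exponent $p^M$ and nilpotency class $<p$, he relates the lower central series to pole orders over the Kummer tower.
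\item The theorem depends on the tower and on its Frobenius. Its analogue for Lubin--Tate $\varphi$-modules over a field other than $\Qp$ is false, because there are then representations of $G_K$ which are not overconvergent (cf. \cite{FX13}).
\end{enumerate}
\end{rem}

\subsection{Strategy of proof}

After replacing $K$ by a finite extension, $\rho$ is trivial modulo $p$. We then construct the matrix of $\varphi$ one $p$-adic digit at a time. At each stage the error is a matrix of characters of order $p$. Its orbit functions have controlled degree, and we must represent it by Artin--Schreier equations with controlled poles.

We therefore pass back and forth between pole orders and Mahler degrees infinitely often, and a multiplicative loss in either direction would grow exponentially. The key point is that the loss is only additive. For a character $\eta$ of order $p$, with ramification break $b(\eta)$ and with orbit functions of maximal degree $\deg\eta$, we show
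$$b(\eta)=e^*\deg\eta+O(1)$$
for an explicit constant $e^*$. The upper bound for $\deg\eta$ comes from estimates on the iterates of $\tau-1$ in period rings. The lower bound is \emph{dual} to the upper bound: on a finite layer of the tower, the Hilbert symbol pairs characters of complementary breaks non-trivially, whereas it vanishes on pairs of characters whose degrees are too small.

\subsection{Structure of the paper}
In \S\ref{sec growth}, we set up the growth conditions on both sides. In \S\ref{sec mahler}, we prove the estimates in period rings. In \S\ref{sec norm}, we compare breaks with degrees. In \S\ref{sec oc}, we carry out the induction and prove the results stated above.

\subsection{Notations}

\subsubsection{Period rings}\label{sub rings}
Let $\Et$ be the tilt of the completion of $\overline K$, with valuation $v(x):=v_p(x^{(0)})$ and ring of integers $\Et^+$. Let $\At:=W(\Et)$ and $\At^+:=W(\Et^+)$, and write $\overline x$ for the reduction of $x\in\At$ modulo $p$. Put $\eps:=(\zeta_n)_n$, $\upi:=(\pi_n)_n$ and $u:=[\upi]$.

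Let $T:=[\eps]-1$ in the cyclotomic case and $T:=u$ in the Kummer case. Let $\A_0\subset\At$ be the $p$-adic completion of $W(k)[\![T]\!][1/T]$, and let $F_0:=\A_0/p$. Let $\A\subset\At$ be the completion of the maximal unramified extension of $\A_0$, and let $\B:=\A[1/p]$. These rings are stable under $\varphi$ and $H$. The field $\A/p$ is a separable closure of $F_0$. For an open subgroup $H'\subset H$, the residue field of $\A^{H'}$ is the field of norms of $\overline K^{H'}$. It is finite separable over $F_0$, with absolute Galois group $H'$ (cf. \cite{Win83}).

\subsubsection{Period matrices}
A \emph{period matrix} of a continuous representation $\rho:H'\to\GL_d(\Qp)$ is a matrix $X\in\GL_d(\B)$ such that
$$\rho(h)=X\,h(X)^{-1},\qquad\forall h\in H'.$$
Its columns form a basis of the $\varphi$-module $(\B\otimes V)^{H'}$, and the matrix of $\varphi$ in this basis is $P:=X^{-1}\varphi(X)$. By \cite[A.1.2]{Fon90}, period matrices exist and are unique up to right multiplication by $\GL_d(\B^{H'})$. If $\rho$ has values in $1+p\Md(\Zp)$, one can take $X\in1+p\Md(\A)$.

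\subsubsection{Valuations}
For $x=\sum_{i\geq0}p^i[x_i]\in\At$, let $w_m(x):=\min_{i\le m}v(x_i)$. Then $w_m$ is $G_K$-invariant and ultrametric, $\At/p^{m+1}$ is complete for it, and (cf. \cite[\S5.1]{Col08})
$$w_m(\varphi x)=p\,w_m(x),\qquad w_{m+1}(px)=w_m(x),\qquad w_m(xy)\ge\min_{i+j=m}\big(w_i(x)+w_j(y)\big).$$
The valuation of a matrix is the minimum over its entries. All characters are continuous, and $C$ denotes a constant which may change from line to line.

\section{Some growth conditions}\label{sec growth}

In this section we define the two sides of Thm. \ref{thm weight}, and we put the tower in a convenient position. We fix a weight $\omega$ and put $\omega_0:=0$. Note that $\omega_m\ge m\omega_1$.

\subsection{The field $\B^\omega$}

Let $\At^\omega$ be the set of $x\in\At$ such that, for some $C$, we have $w_m(x)\ge-C\omega_m$ for all $m\ge1$. It is a subring stable under $\varphi$ and $G_K$. Put $\A^\omega:=\A\cap\At^\omega$ and $\B^\omega:=\A^\omega[1/p]$. For $\omega_m=m$ these are the usual overconvergent rings, and we write $\dagger$ in place of $\omega$. We always have $\At^\dagger\subset\At^\omega$.

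\begin{lem}\label{lem field}
We have $\At^\omega\cap p\At=p\At^\omega$, and every $x\in\At^\omega$ with $\overline x\ne0$ is a unit of $\At^\omega$. Hence $\B^\omega$ is a field and $\B^\omega\cap\A=\A^\omega$.
\end{lem}
\begin{proof}
The first claim follows from $\omega_{m+1}=O(\omega_m)$. For the second, write $x=[\overline x](1-y)$, where $y\in p\At$ and $w_m(y)\ge-C\omega_m$. Since $\omega$ is superadditive, all powers of $y$ satisfy the same bound, and so does $\sum_ny^n$.
\end{proof}

\begin{defn}\label{def conv}
A representation of $H$ is \emph{$\omega$-convergent} if it has a period matrix $X$ with $X^{-1}\varphi(X)\in\GL_d(\B^\omega)$. When $\omega_m=m$, we call it \emph{overconvergent}.
\end{defn}

We will see in Thm. \ref{thm final} that it is equivalent to require $X\in\GL_d(\B^\omega)$. This is the form of overconvergence established in \cite{CC98} and \cite{GP21}.

\subsection{Functions of class $\omega$}

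Put $\delta f(a):=f(a+1)-f(a)$. A continuous function $f:\Zp\to\Md(\Qp)$ has a Mahler expansion $f(a)=\sum_ja_j\binom aj$, where $a_j=\delta^jf(0)$. Let $\deg_mf$ be the largest $j$ such that $v_p(a_j)\le m$, or $0$ if there is none. Thus, for $D\ge0$,
$$\deg_mf\le D\iff\delta^{D+1}f\equiv0\pmod{p^{m+1}}.$$
Say that $f$ is \emph{of class $\omega$} if $\deg_mf=O(\omega_m)$. By Amice's theorem (cf. \cite[\S I.4]{Col10a}), $f$ is locally analytic if and only if $\liminf v_p(a_j)/j>0$, that is, if and only if $\deg_mf=O(m)$.

Recall that $\binom ai\binom aj$ is an integral combination of the $\binom al$ with $l\le i+j$, and that for $\alpha,\beta\in\Zp$,
\begin{equation}\label{eq binom}
\binom{\alpha a+\beta}{j}\in\alpha^j\binom aj+\sum_{l<j}\Zp\binom al.
\end{equation}
In particular, translations preserve $\deg_m$.

\begin{lem}\label{lem functions}
Let $f,g:\Zp\to\Md(\Zp)$ be continuous.
\begin{enumerate}
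\item We have $\deg_m(fg)\le\max_{i+j=m}(\deg_if+\deg_jg)$. If $f\equiv0\pmod p$ and $m\geq1$, the term $i=0$ can be omitted.
\item Let $\ell\ge0$. Then $f$ is of class $\omega$ if and only if the functions $a\mapsto f(a_0+p^\ell a)$, for $0\le a_0<p^\ell$, are.
\item Suppose $f\equiv1\pmod p$, $\deg_mf\le C\omega_m$ for all $m$, and $g(a)=f(a)g(a-1)$. Then $\deg_mg\le C\omega_m+m$ for all $m$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) follows by multiplying the Mahler expansions. For Item (2), let $\delta_\ell:=(1+\delta)^{p^\ell}-1$. Then $\delta$ divides $\delta_\ell$. Also $\delta^{p^\ell}\in(p,\delta_\ell)$, so $\delta^{p^\ell(D+m)}\in(p^{m+1},\delta_\ell^D)$. This gives both implications.

In Item (3), $g$ is constant modulo $p$. The identity $g(a)-g(a-1)=(f(a)-1)g(a-1)$ and Item (1) give
$$\deg_mg\le1+\max_{1\le i\le m}(C\omega_i+\deg_{m-i}g),$$
and we conclude by induction.
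\end{proof}

\subsection{Adapted pairs}

\begin{defn}
Let $E/K$ be a finite extension containing $\zeta_1$, and let $\sigma\in G_E$ topologically generate a copy of $\Zp$. The pair $(E,\sigma)$ is \emph{adapted} if $\sigma$ maps into the inertia subgroup of $\Gal(EL/E)$, and if there is $n_0\ge2$ such that:
\begin{itemize}
\item in the cyclotomic case, $\chi(G_E)=1+p^{n_0}\Zp$ and $v_p(\chi(\sigma)-1)=n_0$;
\item in the Kummer case, $\xi(G_E)=p^{n_0}\Zp$, $v_p(\xi(\sigma))=n_0$ and $\chi(\sigma)=1$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem adapted}
Let $U\subset G_K$ be an open normal subgroup fixing $\zeta_1$. There is an adapted pair $(E,\sigma)$ with $\sigma=\tau^{p^\ell}$ for some $\ell$, such that $G_E\subset U$ and $H\cap G_E=H\cap U$.
\end{lem}
\begin{proof}
Write $U=G_{E'}$. The image under $\chi$ of the inertia group of $E'$ is open in $\Zp^\times$. In the Kummer case, the commutator of $g\in\Gal(E'L/E')$ with a power of $\tau$ in this group is the $(\chi(g)-1)$-th power of the latter. So in both cases, for large $\ell$, the element $\sigma:=\tau^{p^\ell}$ lies in $U$ and maps into the inertia subgroup of $\Gal(E'L/E')$. Define $n_0$ from $\sigma$ as above, and take $E:=E'(\zeta_{n_0})$, resp. $E:=E'(\pi_{n_0})$.
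\end{proof}

\begin{notation}\label{nota adapted}
From here until the end of \S\ref{sub sharp}, we fix an adapted pair $(E,\sigma)$. Put
$$G:=G_E,\qquad H_E:=H\cap G,\qquad N:=G_L\cap G,\qquad \A_E:=\A^{H_E},\qquad F:=\A_E/p,$$
$$\lambda:=v(\eps^{p^{n_0}}-1)=p^{n_0+1}/(p-1).$$
We identify $\Zp$ with $G/H_E$ via $a\mapsto\sigma^aH_E$. Then $G$ acts on $\Zp$ by affine maps $a\mapsto\alpha a+\beta$ with $\alpha\in1+p\Zp$. Here $\alpha=1$ in the cyclotomic case, and $\alpha=\chi(g)$ in the Kummer case. The kernel of this action is $N$, and $\sigma$ acts by $a\mapsto a+1$. For a continuous homomorphism $\rho$ defined on $H_E$ and $h\in N$, put $\rho^\sigma_h(a):=\rho(\sigma^{-a}h\sigma^a)$.
\end{notation}

\begin{lem}\label{lem cocycle}
For $g\in G$, put $Z_g(a):=\rho(\sigma^{-a}g\sigma^{g^{-1}a})$. Then $Z_{gg'}(a)=Z_g(a)Z_{g'}(g^{-1}a)$, and $Z_h(0)=\rho(h)$ for $h\in H_E$. Furthermore, for each $g\in G$ there is $h\in N$ such that
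$$Z_g(a)=\rho^\sigma_h(a)\,Z_g(a-1).$$
\end{lem}
\begin{proof}
The first two claims are immediate. We have $Z_{\sigma^b}=1$ for $b\in\Zp$, and $Z_h=\rho_h^\sigma$ for $h\in N$. If $g$ acts by $a\mapsto\alpha a+\beta$, then $g\sigma^{1/\alpha}$ and $\sigma g$ act in the same way. So $g\sigma^{1/\alpha}=h\sigma g$ with $h\in N$, and we apply the cocycle relation.
\end{proof}

\begin{lem}\label{lem baire}
Let $\rho:H_E\to1+p\Md(\Zp)$ be continuous, and suppose that $\rho^\sigma_h$ is of class $\omega$ for every $h\in N$. Then there is $C$ such that $\deg_m\rho^\sigma_h\le C\omega_m$ for all $h\in N$ and all $m$.
\end{lem}
\begin{proof}
Let $N_C$ be the set of $h\in N$ for which this bound holds. It is closed, and it is stable under products by Lem. \ref{lem functions}(1), so it is a subgroup of the profinite group $N$. The $N_C$ increase with $C$ and cover $N$. By Baire's theorem one of them is open, hence of finite index, and so a later one equals $N$.
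\end{proof}

\section{Mahler estimates in period rings}\label{sec mahler}

In this section we measure the decay of the Mahler coefficients of $a\mapsto\sigma^a(x)$ for $x\in\At$. Conditions of this kind underlie the super-H\"older vectors of \cite{BR22} and the mixed characteristic analytic vectors of \cite{Por}. What matters for us is to obtain the exact rate $\lambda$.

\subsection{Frobenius equations}

Put $\Delta:=\sigma-1$, and for $x\in\At$ let
$$\nu_m(x):=\inf_{j\ge0}\big(w_m(\Delta^jx)-j\lambda\big)\in[-\infty,+\infty].$$
Then $\nu_m$ is ultrametric, $\nu_m\le w_m$ and $\nu_{m+1}(px)=\nu_m(x)$. The Leibniz rule $\Delta^j(xy)=\sum_i\binom ji\Delta^i(x)\,\sigma^i\Delta^{j-i}(y)$ gives
\begin{equation}\label{eq product}
\nu_m(xy)\ge\min_{i+j=m}\big(\nu_i(x)+\nu_j(y)\big),
\end{equation}
where a sum involving $+\infty$ is read as $+\infty$.

\begin{lem}\label{lem AS}
Suppose $\varphi(y)-y=f$ in $\At$, and $\nu_m(f)\ge-b$ with $b\ge0$. Then $\nu_m(y)\ge-b-\lambda$.
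\end{lem}
\begin{proof}
Work modulo $p^{m+1}$. Put $y_j:=\Delta^jy$ and $f_j:=\Delta^jf$, so that $\varphi(y_j)-y_j=f_j$. If $w_m(y_j)<0$, then $w_m(f_j)=p\,w_m(y_j)$. Hence we always have $w_m(y_j)\ge\min(0,j\lambda-b)$. This suffices when $j\lambda\le b+\lambda$.

If $j\lambda>b+\lambda$, then $w_m(f_{j-1})>0$. So $y_{j-1}+\sum_{n\geq0}\varphi^n(f_{j-1})$ converges and is fixed by $\varphi$. It therefore lies in $\mathbb Z/p^{m+1}$ and is killed by $\Delta$. Thus $y_j=-\sum_n\varphi^n(f_j)$, and $w_m(y_j)\ge j\lambda-b$.
\end{proof}

\begin{prop}\label{prop periods}
Let $b_1,\dots,b_M\ge0$ satisfy $b_{i+j}\ge b_i+b_j+\lambda$ whenever $i+j\le M$. Let $X\in1+p\Md(\A)$ be a period matrix of a representation $\rho$ of $H_E$, and let $P=X^{-1}\varphi(X)$. Suppose $\nu_m(P-1)\ge-b_m$ for $1\le m\le M$. Then, for $1\le m\le M$ and $h\in N$,
$$\nu_m(X)\ge-b_m-\lambda\qquad\text{and}\qquad\lambda\deg_m\rho^\sigma_h\le b_m+\lambda.$$
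\end{prop}
\begin{proof}
Write $X=1+Y$ and $P=1+Q$, so that $\varphi(Y)-Y=Q+YQ$. Suppose $\nu_i(Y)\ge-b_i-\lambda$ for $1\le i<m$. Since $p$ divides both $Y$ and $Q$, only the terms with $i,j\ge1$ contribute to \eqref{eq product}, and so $\nu_m(YQ)\ge-b_m$. Lem. \ref{lem AS} gives $\nu_m(Y)\ge-b_m-\lambda$. This proves the first claim by induction. The sequence $b_m+\lambda$ is superadditive, so $X^{-1}=\sum_n(-Y)^n$ satisfies the same bounds.

Apply $\sigma^a$ to the formula expressing $\rho(\sigma^{-a}h\sigma^a)$ in terms of $X$. We get $\rho_h^\sigma(a)=\sigma^a(X)\cdot h\sigma^a(X^{-1})$, whence
$$\delta^j\rho^\sigma_h(0)=\sum_i\binom ji\Delta^i(X)\cdot h\sigma^i\Delta^{j-i}(X^{-1}).$$
Thus $w_m(\delta^j\rho_h^\sigma(0))\ge j\lambda-b_m-\lambda$. An element of $\Zp$ on which $w_m$ is positive is divisible by $p^{m+1}$, and the second claim follows.
\end{proof}

\subsection{The section $s$}

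\begin{prop}\label{prop section}
There are a constant $c_0\ge\lambda$ and a set-theoretic section $s:F\to\A_E$ such that
$$\nu_m(s(f))\ge v(f)-c_0(m+1),\qquad\forall f\in F,\ m\ge0.$$
\end{prop}
\begin{proof}
Call $x\in\At$ \emph{moderate} if, for some $C$, we have $\nu_m(x)\ge-C(m+1)$ for all $m$. By \eqref{eq product}, the moderate elements form a subring of $\At^\dagger$.

\textbf{Step 1:} \emph{Laurent series.}
Let $T_0:=[\eps]^{p^{n_0}}-1$, and let $I$ be the ideal $(p,T_0)$ of $\Zp[\![T_0]\!]$. Since $T_0\in[\overline T_0]+p\At^+$ and $v(\overline T_0)=\lambda$, we have $w_m\ge(j-m)\lambda$ on $I^j$. For the same reason, $w_m(T_0^i)\ge(i-m)\lambda$ for all $i\in\mathbb Z$. We have $\sigma(T_0)\in T_0(1+I)$, so $\Delta(I^j)\subset I^{j+1}$. If $z$ is a unit of $\At$ with $\sigma(z)/z\in1+I$, then the identity
$$\Delta(zg)=z\big((\sigma(z)/z-1)\,\sigma(g)+\Delta g\big)$$
shows by induction that $\Delta^jz\in zI^j$.

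Let $S:=T_0$ in the cyclotomic case and $S:=u$ in the Kummer case. The above applies to $z=S^i$ for all $i\in\mathbb Z$, and gives $\nu_m(S^i)\ge i\,v(\overline S)-m\lambda$. For $f=\sum a_i\overline S^i$ in $F_1:=k(\!(\overline S)\!)$, the lift $s_1(f):=\sum[a_i]S^i\in\A_0$ therefore satisfies
\begin{equation}\label{eq s1}
\nu_m(s_1(f))\ge v(f)-m\lambda.
\end{equation}
In the Kummer case $F_0=F_1$. In the cyclotomic case $F_0=F_1[\eps]$, and the above also applies to $z=[\eps]$. So every element of $F_0$ has a moderate lift in $\A_0$.

\textbf{Step 2:} \emph{a positive rate for a generator of $F$.}
We use Newton's method in the following form. Let $R$ be a commutative ring, complete for a sub-multiplicative valuation $\val$. Let $Q$ be a monic polynomial over $R$, and let $x_0\in R$. Suppose that $x_0$, $Q'(x_0)^{-1}$ and the coefficients of $Q$ have valuation $\ge-C$. If $\val Q(x_0)$ is large in terms of $C$ and $\deg Q$, then $Q$ has a root $y$ with $\val(y-x_0)\ge\val Q(x_0)-C$.

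Write $F=F_0[\overline x]$. Lift the minimal polynomial of $\overline x$ to a monic polynomial $Q$ over $\A_0$ with moderate coefficients, and let $x\in\A_E$ be the root of $Q$ lifting $\overline x$. For $r>0$, put $V_r(y):=\inf_m(w_m(y)+mr)$. The ring $\Lambda_r:=\{y\in\At:V_r(y)>-\infty\}$ is complete for the sub-multiplicative valuation $V_r$. For $y\in\At^\dagger$ we have $V_r(y)\to v(\overline y)$ as $r\to\infty$. Newton's method, starting from $[\overline x]$, thus shows that $x\in\Lambda_r$ for large $r$. By Lem. \ref{lem field}, we can fix $r\ge\lambda$ such that $x$ and $Q'(x)^{-1}$ lie in $\Lambda_r$, and such that $V_r(\Delta^jq)\ge j\lambda-C$ for all $j$ and all coefficients $q$ of $Q$.

Put $\sigma_n:=\sigma^{p^n}$. Since $\sigma_n-1\in(p,\Delta)^{n+1}$ in $\mathbb Z[\Delta]$, we get
\begin{equation}\label{eq sigman}
V_r((\sigma_n-1)^jq)\ge j(n+1)\lambda-C.
\end{equation}
Let $R$ be the ring of sequences $y:\mathbb Z^{\geq0}\to\Lambda_r$ for which
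$$\val(y):=\inf_{a,j}\big(V_r(\delta^jy(a))-j\big)>-\infty.$$
It is complete, and $\val$ is sub-multiplicative by the Leibniz rule. By \eqref{eq sigman}, the polynomial $(\sigma_n^aQ)_a$ over $R$ tends to the constant sequence $Q$ as $n\to\infty$. So for large $n$ it has a root $y_n\in R$, and $y_n\to x$.

Both $y_n(a)$ and $\sigma_n^a(x)$ are roots of $\sigma_n^aQ$, and their reductions tend to $\overline x$ uniformly in $a$ as $n\to\infty$. The roots of $\sigma_n^a\overline Q$ are simple, and have the same mutual distances as those of $\overline Q$. Hence for large $n$ the two reductions agree, and then $y_n(a)=\sigma_n^a(x)$ for all $a$ by Hensel's lemma.

Fix such an $n$. We have shown that $V_r((\sigma_n-1)^jx)\ge j-C$ for all $j$. Since $\Delta^{p^n}\in(p,\sigma_n-1)$ and $r\ge1$, it follows that
\begin{equation}\label{eq slow}
w_m(\Delta^jx)\ge j/p^n-C(m+1).
\end{equation}

\textbf{Step 3:} \emph{improving the rate by Frobenius.}
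Applying $\varphi^{n'}$ multiplies both sides of \eqref{eq slow} by $p^{n'}$. So $\varphi^{n'}(x)$ is moderate once $p^{n'-n}\ge\lambda$. Its reduction still generates $F$ over $F_0$, because $F/F_0$ is separable. Hence there are moderate elements $e_1,\dots,e_l\in\A_E$ whose reductions form a basis of $F$ over $F_1$. If $f=\sum f_i\overline e_i$ with $f_i\in F_1$, then $v(f_i)\ge v(f)-C$, since $F_1$ is complete. By \eqref{eq product} and \eqref{eq s1}, we can take $s(f):=\sum s_1(f_i)e_i$.
\end{proof}

\section{Ramification breaks, and Hilbert symbols}\label{sec norm}

In this section we treat characters of order $p$. Let $\mathcal C_D$ be the space of functions $\Zp\to\Fp$ spanned by the $\binom aj$ with $j\le D$. For $\eta\in\Hom(H_E,\Fp)$, let $\deg\eta$ be the least $D\ge0$ such that $\eta^\sigma_h\in\mathcal C_D$ for all $h\in N$. It is finite by Lem. \ref{lem upper} below. For $f\in F$, let $\eta_f(h):=y-h(y)$, where $y^p-y=f$. Our goal is the following result.

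\subsection{Statement and recollections}

\begin{thm}\label{thm key}
There is a constant $C$ such that every $\eta\in\Hom(H_E,\Fp)$ is of the form $\eta_f$ with $v(f)\ge-\lambda\deg\eta-C$.
\end{thm}

\subsubsection{Breaks}\label{sub breaks}
Let $M$ be a complete discretely valued field with perfect residue field of characteristic $p$, with normalized valuation $v_M$ and maximal ideal $\m_M$. For $\eta\in\Hom(G_M,\Fp)$, let $b(\eta)$ be the least $b\ge0$ such that $\eta$ kills the upper ramification groups $G_M^x$ for all $x>b$. We use two standard facts (cf. \cite[Ch. III, \S2]{FV02}).
\begin{enumerate}
\item If $M=F$, then $\eta=\eta_f$ for some $f$ with $v_F(f)\ge-b(\eta)$.
\item Suppose $M$ has characteristic $0$ and contains $\zeta_1$. Put $e_M^*:=p\,v_M(p)/(p-1)$, and write $(x)\in\Hom(G_M,\Fp)$ for the Kummer character of $x\in M^\times$. For an integer $0<i\le e_M^*$, we have $b(\eta)\le e_M^*-i$ if and only if $\eta=(x)$ with $x\in1+\m_M^i$. If $0<b(\eta)<e_M^*$, then $b(\eta)$ is an integer prime to $p$.
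\end{enumerate}

\subsubsection{Field of norms}\label{sub norms}
Put $z:=\eps$ and $z_n:=\zeta_{n_0+n}$ in the cyclotomic case. Put $z:=\upi$ and $z_n:=\pi_{n_0+n}$ in the Kummer case. Let $E_n:=E(z_n)$. Its Galois group $G_n$ is the stabilizer of $p^n\Zp$ in $G$, and $E_n/E$ is totally ramified of degree $p^n$. Put $e^*:=e_E^*$, so that $e^*_{E_n}=e^*p^n$. Let $\psi_n$ be the Herbrand function of $\cup_iE_i$ over $E_n$. We use the following facts from \cite[\S\S2.2, 3.1, 3.3]{Win83}.
\begin{enumerate}
\item Given $r$, for large $n$ there is a ring isomorphism $\mathcal O_F/\m_F^r\simeq\mathcal O_{E_n}/\m_{E_n}^r$ which sends $z$ to $z_n$.
\item Under the identification $G_F=H_E$, we have $G_F^{\psi_n(x)}=H_E\cap G_n^x$.
\end{enumerate}
Applying (1) to $\eps-1$, resp. to $\upi$, we find $v_F=(e^*/\lambda)\,v$.

\begin{lem}\label{lem upper}
There is $C_1\geq0$ such that $e^*\deg\eta\le b(\eta)+C_1$ for all $\eta\in\Hom(H_E,\Fp)$.
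\end{lem}
\begin{proof}
Write $\eta=\eta_f$ with $v(f)\ge-\lambda b(\eta)/e^*$, and let $y^p-y=f$. For $h\in N$ we have $\eta^\sigma_h(a)=(1-h)\sigma^ay$, so the $j$-th Mahler coefficient is $(1-h)\Delta^jy$. The element $\Delta^jf$ is fixed by the normal subgroup $N$. By Prop. \ref{prop section}, it has positive valuation when $j\lambda>\lambda b(\eta)/e^*+c_0$. In that case $\Delta^jy\in\Fp-\sum_n(\Delta^jf)^{p^n}$ is also fixed by $N$.
\end{proof}

\begin{lem}\label{lem psi}
There is $C_2>0$ such that, for large $n$, we have $\psi_n(x)=x$ whenever $0\le x\le e^*p^n-C_2$.
\end{lem}
\begin{proof}
The element $z$ is not a $p$-th power in $F_0$, hence not in the separable extension $F$. So $z\notin F^{\times p}(1+\m_F^{C_2})$ for some integer $C_2>0$. By \S\ref{sub norms}(1), $z_n\notin E_n^{\times p}(1+\m_{E_n}^{C_2})$ for large $n$. By \S\ref{sub breaks}(2), the break of $E_{n+1}=E_n(z_n^{1/p})$ over $E_n$ then exceeds $e^*p^n-C_2$. Finally, $\psi_n$ is the composite of the Herbrand functions of the extensions $E_{i+1}/E_i$ for $i\ge n$.
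\end{proof}

\subsection{Two computations of cup products}

By \eqref{eq binom}, each $\mathcal C_D$ is a $G$-module. The space $\mathcal C_{p^n-1}$ consists of all functions on $\mathbb Z/p^n=G/G_n$. By Shapiro's lemma, evaluation at $0$ gives isomorphisms $H^i(G,\mathcal C_{p^n-1})\simeq H^i(G_n,\Fp)$. For $D<p^n$, let
$$W_n(D)\subset H^1(G_n,\Fp)$$
be the image of $H^1(G,\mathcal C_D)$. Restriction maps $W_n(D)$ into $W_{n+1}(D)$.

\begin{lem}\label{lem orth}
\begin{enumerate}
\item If $\deg\eta<D<p^n$, then $\eta$ extends to an element of $W_n(D)$.
\item If $\eta\in W_n(D)$, $\theta\in W_n(D')$ and $D+D'\le p^n-2$, then $\cores_{E_n/E}(\eta\cup\theta)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For Item (1), the last formula of Lem. \ref{lem cocycle} shows that the cocycle $Z$ attached to $\eta$ has values in $\mathcal C_D$.

For Item (2), under Shapiro's isomorphism the cup product is induced by multiplication of functions, and corestriction is induced by summation over $\mathbb Z/p^n$. This summation is the operator $\delta^{p^n-1}$, which kills $\mathcal C_D\cdot\mathcal C_{D'}\subset\mathcal C_{p^n-2}$.
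\end{proof}

The next identity is classical in the computation of Hilbert symbols.

\begin{lem}\label{lem symbol}
Let $M$ be as in \S\ref{sub breaks}(2). Let $\alpha,\beta\in\m_M$ satisfy $v_M(\alpha\beta)=e_M^*$, and put $\gamma:=1-\alpha\beta$. Then $(1-\alpha)\cup(1-\beta)=(\gamma)\cup(\alpha)$.
\end{lem}
\begin{proof}
The character $(\gamma)$ is unramified. As the residue field is perfect, any unit is the product of a $p$-th power and a principal unit, so it is a norm from $M(\gamma^{1/p})$. Hence $(\gamma)\cup(x)=0$ for every unit $x$. The elements $(1-\alpha)/\gamma$ and $\alpha(1-\beta)/\gamma$ have sum $1$, so their cup product vanishes by the Steinberg relation. Expanding it, and using $(1-\alpha)\cup(\alpha)=0$, gives the result.
\end{proof}

\subsection{The duality argument}

\begin{proof}[Proof of Thm. \ref{thm key}]
By \S\ref{sub breaks}(1), it suffices to show that $b(\eta)\le e^*\deg\eta+C$.

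\textbf{Step 1:} \emph{enlarging the residue field.}
The Hilbert symbol may be degenerate when $k$ is infinite, so we first make a base change. Let $\wt k$ be the perfect closure of the rational function field $\overline k(t)$. Put $\wt K:=K\otimes_{W(k)}W(\wt k)$, embed $\overline K$ in an algebraic closure of $\wt K$, and put $\wt E:=E\wt K$. The extension $\wt E/E$ has ramification index $1$ and residue field $\wt k$. The image of $G_{\wt E}\to G$ is the inertia group, and $\wt EL/\wt E$ is totally ramified.

We can thus choose $\wt\sigma\in G_{\wt E}$ with the same image as $\sigma$ in $\Gal(EL/E)$. After replacing $\wt\sigma$ by its pro-$p$ component, $(\wt E,\wt\sigma)$ is an adapted pair over $\wt K$, with the same $n_0$ and $e^*$. We mark the objects attached to it with a tilde. The group $\wt G$ acts on $\Zp$ through $G$, so pullback maps $W_n(D)$ into $\wt W_n(D)$.

This base change has two useful properties. First, $H^2(G_n,\Fp)\to H^2(\wt G_n,\Fp)$ is zero, because every Brauer class of $E_n$ splits over the maximal unramified extension. Second, put
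$$\gamma:=1+[t](\zeta_1-1)^p\in\wt E.$$
Then $\wt E(\gamma^{1/p})/\wt E$ is unramified of degree $p$. Indeed, its residue extension is given by $y^p-y=t$, which has no solution in $\wt k$.

\textbf{Step 2:} \emph{descent to a finite layer.}
Let $D:=\deg\eta$, and choose $n_1$ with $p^{n_1}>D+1$. By Lem. \ref{lem orth}(1), $\eta$ extends to an element of $W_{n_1}(D+1)$. For $n\ge n_1$, let $\eta_n\in W_n(D+1)$ be its restriction to $G_n$, and let $b_n:=b(\eta_n)$. The sequence $b_n$ is bounded, since
$$b_n\le\psi_{E_n/E_{n_1}}(b_{n_1})\le\psi_{n_1}(b_{n_1}).$$
Fix $n$ so large that Lem. \ref{lem psi} applies to both $E$ and $\wt E$, and that $b_n\le e^*p^n-C_2$. By \S\ref{sub norms}(2), we have $b(\eta)\le\psi_n(b_n)=b_n$. It is therefore enough to derive a contradiction from
\begin{equation}\label{eq absurd}
b_n\ge e^*(D+4)+\wt C_1+\wt C_2.
\end{equation}

\textbf{Step 3:} \emph{a character which pairs non-trivially with $\eta_n$.}
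By \S\ref{sub breaks}(2), $\eta_n=(1-\alpha)$, where $v_{E_n}(\alpha)=e^*p^n-b_n$ is prime to $p$. Define $\beta\in\wt E_n$ by $1-\alpha\beta=\gamma$. Then $\beta$ has valuation $b_n$. Put $\theta_n:=(1-\beta)$. Lem. \ref{lem symbol} and the projection formula give
\begin{equation}\label{eq nonzero}
\cores_{\wt E_n/\wt E}(\eta_n\cup\theta_n)=(\gamma)\cup(N_{\wt E_n/\wt E}\,\alpha)\ne0.
\end{equation}
Here the class is non-zero because the norm of $\alpha$ has valuation prime to $p$, and hence is not a norm from $\wt E(\gamma^{1/p})$.

\textbf{Step 4:} \emph{conclusion.}
We have $b(\theta_n)\le e^*p^n-b_n\le e^*p^n-\wt C_2$. By Lem. \ref{lem psi}, the restriction $\theta$ of $\theta_n$ to $H_{\wt E}$ also has break at most $e^*p^n-b_n$. By Lem. \ref{lem upper} and \eqref{eq absurd},
$$\deg\theta\le p^n-D-4.$$
So $\theta$ extends to some $\theta_n'\in\wt W_n(p^n-D-3)$, and $\cores(\eta_n\cup\theta_n')=0$ by Lem. \ref{lem orth}.

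The character $\theta_n-\theta_n'$ vanishes on $H_{\wt E}$, so it is determined by its value at $\wt\sigma^{p^n}$. It is therefore a multiple of $(z_n)$. The class $\eta_n\cup(z_n)$ comes from $E_n$, so it vanishes over $\wt E_n$ by Step 1. Thus $\cores(\eta_n\cup\theta_n)=0$, which contradicts \eqref{eq nonzero}.
\end{proof}

\section{Overconvergence of $\varphi$-modules}\label{sec oc}

In \S\ref{sub sharp}, we compare poles and degrees for representations which are trivial modulo $p$. In \S\ref{sub proofs}, we deduce the main theorems. The corollaries are proved in \S\ref{sub cors}.

\subsection{Poles and degrees}\label{sub sharp}

Enlarge the constant $c_0$ of Prop. \ref{prop section} so that Thm. \ref{thm key} holds with $C=c_0$. It depends only on the tower and on the adapted pair.

\begin{thm}\label{thm sharp}
Let $(\beta_m)_{m\ge1}$ be non-negative real numbers with $\beta_{i+j}\ge\beta_i+\beta_j+7c_0$. Let $\rho:H_E\to1+p\Md(\Zp)$ be a continuous representation.
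\begin{enumerate}
\item Let $X\in1+p\Md(\A)$ be a period matrix of $\rho$ with $w_m(X^{-1}\varphi(X))\ge-\beta_m$ for all $m\ge1$. Then, for all $m\ge1$ and $h\in N$,
$$\lambda\deg_m\rho_h^\sigma\le\beta_m+2c_0\qquad\text{and}\qquad w_m(X)\ge-\beta_m-2c_0.$$
\item Conversely, suppose $\lambda\deg_m\rho^\sigma_h\le\beta_m$ for all $m\ge1$ and $h\in N$. Then $\rho$ has a period matrix $X\in1+p\Md(\A)$ with $w_m(X^{-1}\varphi(X))\ge-\beta_m-2c_0$ for all $m\geq1$.
\end{enumerate}
\end{thm}
\begin{proof}
For $m>i\ge1$ we have $\beta_m\ge\beta_i+7c_0(m-i)$. So if $q\in\Md(F)$ and $v(q)\ge-\beta_i-c_0$, then Prop. \ref{prop section} gives
\begin{equation}\label{eq digits}
\nu_i(p^is(q))\ge-\beta_i-2c_0,\qquad\nu_m(p^is(q))\ge-\beta_m+c_0\quad\text{for }m>i.
\end{equation}

Consider Item (1). Write $P=X^{-1}\varphi(X)=1+\sum_{i\ge1}p^is(q_i)$ with $q_i\in\Md(F)$. We have
$$v(q_m)=w_m\Big(P-1-\sum_{i<m}p^is(q_i)\Big),$$
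so $v(q_m)\ge-\beta_m$ by induction and \eqref{eq digits}. Hence $\nu_m(P-1)\ge-\beta_m-c_0$. Now apply Prop. \ref{prop periods} with $b_m=\beta_m+c_0$.

Consider Item (2). We construct matrices $q_i\in\Md(F)$ with $v(q_i)\ge-\beta_i-c_0$, and matrices $X_m\in1+p\Md(\A)$, such that:
\begin{itemize}
\item $\varphi(X_m)=X_mP_m$, where $P_m:=1+\sum_{1\le i<m}p^is(q_i)$;
\item $\varrho_m(h):=X_m\,h(X_m)^{-1}$ is congruent to $\rho(h)$ modulo $p^m$, for $h\in H_E$.
\end{itemize}
The first property shows that $\varrho_m(h)$ is fixed by $\varphi$. So $\varrho_m$ is a continuous representation $H_E\to1+p\Md(\Zp)$, with period matrix $X_m$. We start with $X_1=1$. Suppose that $q_1,\dots,q_{m-1}$ and $X_m$ have been constructed.

\textbf{Step 1:} \emph{the degree of the error.}
We claim that
\begin{equation}\label{eq error}
\lambda\deg_m(\varrho_m)^\sigma_h\le\beta_m,\qquad\forall h\in N.
\end{equation}
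This is clear if $m=1$. If $m\ge2$, put $b_i:=\beta_i+2c_0$ for $i<m$, and put $b_m:=\beta_m-c_0$. These numbers are non-negative, and $b_{i+j}\ge b_i+b_j+\lambda$ for $i+j\le m$. Since $P_m$ has no $m$-th digit, \eqref{eq digits} gives $\nu_i(P_m-1)\ge-b_i$ for all $i\le m$. So \eqref{eq error} follows from Prop. \ref{prop periods}.

\textbf{Step 2:} \emph{the next digit.}
Both $\rho$ and $\varrho_m$ are trivial modulo $p$, so
$$\eta:=p^{-m}(\rho-\varrho_m)\bmod p$$
is a homomorphism from $H_E$ to the additive group $\Md(\Fp)$. By the hypothesis and \eqref{eq error}, its entries have degree at most $\beta_m/\lambda$. By Thm. \ref{thm key}, there are $q_m\in\Md(F)$ with $v(q_m)\ge-\beta_m-c_0$, and $y\in\Md(\A)$, such that
$$\varphi(\overline y)-\overline y=q_m,\qquad\eta(h)=\overline y-h(\overline y).$$
The matrix $X':=X_m+p^my$ then satisfies $\varphi(X')\equiv X'P_{m+1}$ and $X'h(X')^{-1}\equiv\rho(h)$ modulo $p^{m+1}$. Since $\varphi-1$ is surjective on $\A/p$, successive approximation yields an exact solution $X_{m+1}$ of $\varphi(X_{m+1})=X_{m+1}P_{m+1}$ with $X_{m+1}\equiv X'\pmod{p^{m+1}}$. This completes the induction.

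The limit $X$ of the $X_m$ is a period matrix of $\rho$, and $X^{-1}\varphi(X)=1+\sum_ip^is(q_i)$. The required bound follows from \eqref{eq digits}.
\end{proof}

\subsection{Proof of the main theorems}\label{sub proofs}

Let $\rho:H\to\GL(V)$ be continuous, and choose a basis in which $\rho$ has values in $\GL_d(\Zp)$. Let $U\subset G_K$ be any open normal subgroup fixing $\zeta_1$ such that $\rho$ is trivial modulo $p$ on $H\cap U$. Let $(E,\sigma)$ be given by Lem. \ref{lem adapted}, and use Notation \ref{nota adapted}. Then $H_E$ is normal in $H$, and $N=G_L\cap U$. The following contains Thm. \ref{thm weight}.

\begin{thm}\label{thm final}
For any weight $\omega$, the following are equivalent.
\begin{enumerate}
\item[(a)] $V$ is $\omega$-convergent.
\item[(b)] $\rho^\tau_h$ is of class $\omega$ for every $h\in G_L$.
\item[(c)] $\rho^\sigma_h$ is of class $\omega$ for every $h\in N$.
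\item[(d)] $\rho$ has a period matrix in $\GL_d(\B^\omega)$.
\end{enumerate}
\end{thm}
\begin{proof}
For large $C$, the sequence $\beta_m:=C\omega_m-7c_0$ satisfies the hypothesis of Thm. \ref{thm sharp}, and $\beta_m\ge C\omega_m/2$. Put $\B_E:=\A_E[1/p]$ and $\B_E^\omega:=\B_E\cap\B^\omega$. The field $\B_E^\omega$ contains $s(F)$, so it is $p$-adically dense in $\B_E$.

\textbf{Step 1:} (b)$\Leftrightarrow$(c).
Lem. \ref{lem functions}(2) gives (b)$\Rightarrow$(c). Assume (c), and let $h\in G_L$. Then $h':=\sigma^{-1}h\sigma h^{-1}$ lies in $N$, and $\rho_h^\sigma(a+1)=\rho^\sigma_{h'}(a)\rho^\sigma_h(a)$. By Lem. \ref{lem functions}(3), $\rho_h^\sigma$ is of class $\omega$. Apply this to the conjugates $\tau^{-a_0}h\tau^{a_0}$, and use Lem. \ref{lem functions}(2) to obtain (b).

\textbf{Step 2:} (a)$\Rightarrow$(c).
Let $X$ be a period matrix with $P=X^{-1}\varphi(X)\in\GL_d(\B^\omega)$. There is $M\in\GL_d(\B_E)$ such that $XM\in1+p\Md(\A)$. This condition on $M$ is $p$-adically open, so we can take $M\in\GL_d(\B^\omega_E)$. The matrix of $\varphi$ attached to $XM$ is $M^{-1}P\varphi(M)$. It lies in $1+p\Md(\A^\omega)$ by Lem. \ref{lem field}. Now apply Thm. \ref{thm sharp}(1).

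\textbf{Step 3:} (c)$\Rightarrow$(d).
By Lem. \ref{lem baire} and Thm. \ref{thm sharp}(2), $\rho|_{H_E}$ has a period matrix $X'\equiv1\pmod p$ such that $X'^{-1}\varphi(X')$ has entries in $\A^\omega$. By Thm. \ref{thm sharp}(1), with a larger $C$, we have $X'\in\GL_d(\A^\omega)$. So $(\B^\omega\otimes V)^{H_E}$ is the $\B_E^\omega$-vector space with basis the columns of $X'$. The finite group $H/H_E$ acts on it semi-linearly, and acts faithfully on the dense subfield $\B_E^\omega$ of $\B_E$. By Hilbert 90 there is an $H$-invariant basis, which is (d).

Finally, (d)$\Rightarrow$(a) is clear.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm main}]
The equivalence of (1) and (2) is Thm. \ref{thm final} for $\omega_m=m$.

\textbf{Step 1:} (2)$\Rightarrow$(3).
Let $Z$ be the cocycle on $G=G_E$ attached to $\rho|_{H_E}$ in Lem. \ref{lem cocycle}. By that lemma, Lem. \ref{lem baire} and Lem. \ref{lem functions}(3), there is $C\ge1$ such that $\deg_mZ_g\le Cm$ for all $g\in G$ and all $m$.

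Put $r:=1/(2C)$. Let $\mathcal A$ be the Banach algebra of functions $f=\sum a_j\binom aj$ from $\Zp$ to $\Qp$ with $v_p(a_j)-rj\to\infty$, with valuation $\val(f):=\inf_j(v_p(a_j)-rj)$. The non-zero Mahler coefficients of $Z_g$ and of $Z_g-Z_{g'}$ satisfy $j\le Cv_p(a_j)$. Hence $Z_g\in\Md(\mathcal A)$, and
$$\val(Z_g-Z_{g'})\ge\tfrac12\inf_av_p\big(Z_g(a)-Z_{g'}(a)\big).$$
Since $(g,a)\mapsto Z_g(a)$ is continuous on a compact space, $g\mapsto Z_g$ is continuous from $G$ to $\Md(\mathcal A)$.

Let $\phi$ be the operator $f(a)\mapsto f(\alpha a+\beta)$, where $\alpha\in1+p\Zp$ and $\beta\in\Zp$. By \eqref{eq binom}, $\phi-1$ raises $\val$ by at least $r$. So $\phi^{p^n}-1$ raises it by at least $(n+1)r$. An affine map close enough to the identity is the product of the $p^n$-th powers of such a translation and such a dilation. Thus $G$ acts norm-continuously on $\mathcal A$.

It follows that
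$$(g\cdot f)(a):=Z_g(a)\,f(g^{-1}a)$$
defines a norm-continuous representation of $G$ on $\mathcal A^d$. Evaluation at $0$ is an $H_E$-equivariant surjection $\mathcal A^d\to V$. The representation $\mathrm{Ind}_G^{G_K}\mathcal A^d$ is again norm-continuous. Its restriction to $H$ has $\mathrm{Ind}_{H_E}^H\mathcal A^d$ as a direct summand, and the latter surjects onto $V$.

\textbf{Step 2:} (3)$\Rightarrow$(4).
For $n\ge1$, let $G(n)$ be the set of $g\in G_K$ such that $\|g-1\|\le p^{-n}$ on the Banach space. These are open subgroups, and $G(n)^p[G(1),G(n)]\subset G(n+1)$. Hence $P_n(G(1))\subset G(n)$. Take $G:=G(1)$, and let $\Lambda$ be the unit ball of the quotient norm on $V$.

\textbf{Step 3:} (4)$\Rightarrow$(1).
Let $G$ and $\Lambda$ be as in (4), and choose the subgroup $U$ inside $G$. We check condition (c) of Thm. \ref{thm final}. It does not depend on the basis of $V$, so we use a basis of $\Lambda$.

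Given $h\in N$, put $h_1:=h$ and $h_{i+1}:=\sigma^{-1}h_i\sigma h_i^{-1}$. Then $h_i$ and all its conjugates by $\sigma^a$ lie in $N\cap P_i(G)$. So the function $f_i:=\rho^\sigma_{h_i}-1$ is divisible by $p^i$. From $\sigma^{-1}h_i\sigma=h_{i+1}h_i$ we get
$$f_i(a+1)=f_i(a)+f_{i+1}(a)+f_{i+1}(a)f_i(a).$$
Give $f_i$ the grade $i$. By this formula, $\delta$ sends a monomial in the $f_i$ to a sum of monomials of strictly larger total grade. Thus $\delta^jf_1$ is divisible by $p^{j+1}$, and $\deg_m\rho^\sigma_h\le m$.
\end{proof}

\subsection{Proof of the corollaries}\label{sub cors}

\begin{proof}[Proof of Cor. \ref{cor anab}]
By local duality, an isomorphism $G_K\simeq G_{K'}$ respects the cyclotomic characters (cf. \cite[Prop. 1.1]{Moc97}), and hence their kernels. Condition (4) of Thm. \ref{thm main} depends only on the pair of profinite groups $H\subset G_K$.
\end{proof}

\begin{proof}[Proof of Cor. \ref{cor free}]
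By Shafarevich's theorem, the maximal pro-$p$ quotient $G_K(p)$ is free of rank $n+1$ (cf. \cite[Thm. 7.5.11]{NSW08}). Let $R$ be the image of $H^c$ in $G_K(p)$. Since $G_K/H^c\simeq\Zp$, the group $R$ is the maximal pro-$p$ quotient of $H^c$. Since $p$ is odd, $[H^c:H]$ is prime to $p$, so $R$ is also the image of $H$. We can thus choose $\tau$ and $x_1,\dots,x_n\in H$ whose images form a basis of $G_K(p)$. The elements $\tau^{-a}x_i\tau^a$ topologically generate $R$, so the map of the corollary is injective.

Conversely, let $f_1,\dots,f_n$ lie in the group $\mathcal F:=\mathcal C^0(\Zp,1+p\Md(\Zp))$. Form $\mathcal F\rtimes\tau^{\Zp}$, where $(\tau^{-1}f\tau)(a)=f(a+1)$. Modulo any power of $p$, the translates of the $f_i$ generate a finite $p$-group. So $x_i\mapsto f_i$ and $\tau\mapsto\tau$ define a continuous homomorphism from $G_K(p)$ to $\mathcal F\rtimes\tau^{\Zp}$. Restricting it to $R$ and evaluating at $0$ gives $\rho$ with $\rho^\tau_{x_i}=f_i$.

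If $\rho|_H$ is overconvergent, then the $f_i$ are locally analytic by Thm. \ref{thm main}. If the $f_i$ are locally analytic, then $\deg_mf_i\le Cm$ for some $C$. This bound is preserved by translations, products and uniform limits, so it holds for $\rho^\tau_h$ for all $h\in H$. By Thm. \ref{thm main}, $\rho|_H$ is overconvergent.
\end{proof}

\end{document}
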